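\documentclass[11pt,twoside]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\Gr{{\mathbf G}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{\bf Additive dimension and a theorem of\\ Schoen and Shkredov}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if $A$ is a finite subset of an abelian group and $|A+A|\le K|A|$, then every dissociated subset of $A$ has at most $2K+2\log_3(|A|/K)+O(1)$ elements. This is sharp up to the additive constant. The method also gives Freiman's theorem with rank $2K+O(1)$ and size $O(4^K/K)|A|$, and both bounds are optimal up to the implied constants.
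\end{abstract}

\section{Introduction}

Throughout, $\Gr$ is an abelian group. A finite set $\Lambda\subseteq\Gr$ is {\it dissociated} when its $2^{|\Lambda|}$ subset sums are pairwise distinct. The {\it additive dimension} $\dim(A)$ of a finite set $A$ is the largest size of a dissociated subset of $A$. Upper bounds for it play a central part in work on Freiman's theorem and on progression-free sets, see for instance \cite{BK,Chang}. Our starting point is the following pair of results, due to Sanders \cite{Sanders_Shkredov,Sanders_log} and to Schoen and Shkredov \cite{SS}, respectively.

\begin{theorem}\label{t:Sanders}
If $|A|\ge2$ and $|A+A|\le K|A|$, then $\dim(A)\ll K\log|A|$.
\end{theorem}

\begin{theorem}\label{t:SS}
If $|A|\ge4$ and $|A+A|\le K|A|$, then
$$\dim(A)\ll\log|A|+K(\log 2K)^8\log\log|A|\,.$$
\end{theorem}

Shkredov \cite{Shkredov} obtained estimates of the second type with a smaller power of $\log 2K$. These arguments combine a structure theorem with Chang's covering lemma. That lemma costs a factor $\log 2K$ even if one starts from Raghavan's structure theorem \cite{Raghavan} or from the Polynomial Freiman--Ruzsa Conjecture. Conlon, Fox, Pham and Yepremyan \cite{CFPY} studied the smaller quantity $d_*(A)$, the least size of a set whose $\{0,\pm1\}$-span contains $A$. They proved that $d_*(A)\ll K\log\log|A|+\log|A|$, and that $d_*(A)\ll K\log r+\log|A|$ in groups of exponent $r$. (They assume $|A-A|\le K|A|$ and remark that sums can be treated in the same way.) They also noted the lower bound of order $K+\log|A|$.

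We prove that $\dim(A)\ll K+\log|A|$ in every abelian group, and we find the constants. By Theorem \ref{t:dim} below, $|A+A|\le K|A|$ implies
$$\dim(A)\le 2K+2\log_3(|A|/K)+O(1)\,.$$
Example \ref{ex:sharp} attains this bound, up to the additive constant, with $|A|$ ranging from about $2K$ to about $K3^{2K}$. For much larger sets, namely when $K=o(\log|A|)$, the same theorem gives the asymptotically sharp estimate $\dim(A)\le(1+o(1))\log_2|A|$.

The main step is Theorem \ref{t:cover}, which covers $A$ by at most $2K$ translates of a coset progression of rank $K^{1/2+o(1)}$. Theorem \ref{t:stability} describes the sets for which nearly $2K$ translates are needed. In Section 6 we apply these results to the Freiman--Green--Ruzsa theorem and to Ruzsa's conjecture on groups of bounded exponent. The last section deals with difference sets and with the questions that we leave open.

As in \cite{SS}, and in the work of Jing, Kong and Roy \cite{JKR} on bounded exponent, we begin with a coarse covering supplied by a theorem of Sanders. We then merge its translates by adding randomly chosen generators. This is related to the growth of components under randomly exposed colours in \cite{CFPY}, where $O(K)$ colours are used. The saving here comes from sampling elements rather than differences: $\sqrt K$ elements already determine about $K$ differences.

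\section{Notation}

We write $kA$ for the $k$-fold sumset of $A$ and $\Span(U)$ for the set of all sums $\sum_{u\in U}\eps_uu$ with $\eps_u\in\{0,\pm1\}$. The set $A$ is always finite and nonempty, so that $K\ge1$.

A {\it coset progression} is a set presented in the form
$$Q=x_0+H+\{l_1x_1+\dots+l_\rho x_\rho ~:~ 0\le l_i\le L_i\}\,,$$
where $H$ is a finite subgroup and the $L_i$ are positive integers. Its {\it rank} is $\rk(Q)=\rho$ and its {\it volume} is $\vol(Q)=|H|\prod_i(L_i+1)$. Both depend on the presentation. We have $|Q|\le\vol(Q)$, and $Q$ is {\it proper} if equality holds. A coset progression of the form $H+\{\sum_i l_ix_i:|l_i|\le L_i\}$ is called {\it centred}; it is symmetric and contains $0$. The progression $kQ$ and the centred progression $Q-Q$ both have rank $\rho$, and
\begin{equation}\label{f:vol}
\vol(kQ)\le k^\rho\vol(Q)\,,\qquad \vol(Q-Q)\le2^\rho\vol(Q)\,.
\end{equation}

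We put $[n]=\{1,\dots,n\}$ and denote the standard basis of $\Z^m$ by $e_1,\dots,e_m$. Logarithms without a subscript have base $2$. All constants implied by $\ll$ and $O(\cdot)$ are absolute.

\section{Preliminaries}

We need three classical facts, all of which can be found in \cite{TV}. The first two are the Pl\"unnecke--Ruzsa inequality and Ruzsa's covering lemma.

\begin{lemma}\label{l:PR}
If $|A+A|\le K|A|$ or $|A-A|\le K|A|$, then $|kA-lA|\le K^{k+l}|A|$ for all integers $k,l\ge0$.
\end{lemma}

\begin{lemma}\label{l:Ruzsa}
For finite nonempty sets $A,M\subseteq\Gr$ there is $T\subseteq A$ with $|T|\le|A+M|/|M|$ and $A\subseteq T+M-M$.
\end{lemma}

The third is a special case of Kneser's theorem.

\begin{lemma}\label{l:Kneser}
If $F\subseteq\Gr$ is finite, $0\in F$ and $|F+F|<\frac32|F|$, then $F+F$ is a subgroup.
\end{lemma}

The only deep result that we use is \cite[Theorem 1.1]{Sanders_BR}, quoted here in a slightly weakened form.

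\begin{theorem}\label{t:BR}
Let $A,S\subseteq\Gr$ be finite nonempty sets with $|A+S|\le K\min\{|A|,|S|\}$. Then $A-A+S-S$ contains a proper coset progression of rank $O(\log^62K)$ with at least $\exp(-O(\log^72K))|A|$ elements.
\end{theorem}

\begin{corollary}\label{c:coarse}
If $|A+A|\le K|A|$ or $|A-A|\le K|A|$, then $A\subseteq T+P$ for some $T\subseteq A$ and some centred coset progression $P$ with
$$\log|T|\ll\log^72K\,,\qquad\rk(P)\ll\log^62K\,,\qquad\vol(P)\le\exp(O(\log^62K))|A|\,.$$
\end{corollary}

\begin{proof}
Let $M\subseteq2A-2A$ be given by Theorem \ref{t:BR} with $S=\pm A$. By Lemma \ref{l:PR} we have $\vol(M)=|M|\le K^4|A|$ and $|A+M|\le K^5|A|$. Take $P=M-M$ and apply Lemma \ref{l:Ruzsa} and (\ref{f:vol}).
\end{proof}

\section{Coverings of sets with small doubling}

Let $T\subseteq\Gr$ be a finite set, $P$ a centred coset progression and $U$ a nonempty subset of $T$. Form a graph on $T$ by joining distinct points $y,y'$ whenever
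$$y-y'\in 2P+U-U\,.$$
We call the non-isolated vertices {\it $U$-linked} and denote their number by $\ell_P(U)$. A point that is $U$-linked remains linked when $U$ is enlarged. Linked points allow us to reduce the number of translates in a covering.

\begin{lemma}\label{l:merge}
There are $T_1\subseteq T$ and a centred coset progression $P_1$ such that $T+P\subseteq T_1+P_1$ and
$$|T_1|\le|T|-\tfrac12\ell_P(U)\,,\qquad\rk(P_1)=\rk(P)+|U|\,,\qquad\vol(P_1)\le3^{\rk(P_1)}\vol(P)\,.$$
\end{lemma}

\begin{proof}
In each component with at least two vertices, properly two-colour a spanning tree and delete a largest colour class. Let $T_1$ consist of all remaining vertices. Every deleted vertex has a neighbour in $T_1$, so we can take $P_1=3P+\Span(U)$.
\end{proof}

The next lemma is the heart of the paper. It says that if no small set links many points, then most sums in $T+B$ have few representations. When $B=T$ the coincidences $y+x=x+y$ cannot be avoided, and this accounts for the exception $y'=t(x)$ in the statement.

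\begin{lemma}\label{l:key}
Let $|T|=n$, $L\in[n]$ and $0<\delta\le n$. Suppose that $\ell_P(U)<\delta$ for every nonempty $U\subseteq T$ with $|U|\le30\sqrt{n/L}$. Let $B\subseteq T+P$ with $|B|\ge n/2$, and let $t:B\to T$ satisfy $x-t(x)\in P$ for all $x\in B$. Then there is a set of \emph{good} pairs in $T\times B$ with the following properties.
\begin{itemize}
\item[\rm(a)] Fewer than $2\delta|B|$ pairs in $T\times B$ are not good.
\item[\rm(b)] For each good pair $(y,x)$, fewer than $L$ good pairs $(y',x')$ satisfy $y'+x'=y+x$ and $y'\notin\{y,t(x)\}$.
\end{itemize}
In particular, every element of $\Gr$ is the sum of at most $L+1$ good pairs.
\end{lemma}

\begin{proof}
Write $\ell=\ell_P$, $m=\lceil\sqrt{n/L}\,\rceil$ and $\theta=\delta/(12m)$. Note that $14m\le30\sqrt{n/L}$. Among the nonempty sets $U\subseteq T$ with $|U|\le14m$, choose one that maximizes $\ell(U)-\theta|U|$. Comparison with a singleton gives $\theta(|U|-1)\le\ell(U)<\delta$, so $|U|\le12m$. By maximality,
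\begin{equation}\label{f:max}
\ell(U\cup V)-\ell(U)\le\theta|V|\qquad\mbox{for all } V\subseteq T \mbox{ with } |V|\le2m\,.
\end{equation}
Let $T'$ be the set of points of $T$ that are not $U$-linked. Then $|T'|>n-\delta$. Since $0\in U-U$, distinct points of $T'$ never differ by an element of $2P$.

For $y\in T'$, let $B_y$ be the set of those $x\in B$ for which the equation
\begin{equation}\label{f:eq}
y+x=y'+x'\,,\qquad y'\in T'\setminus\{y,t(x)\}\,,\quad x'\in B
\end{equation}
has at least $L$ solutions $(y',x')$. Declare $(y,x)$ good if $y\in T'$ and $x\notin B_y$. Then (b) holds. Writing $\alpha_y=|B_y|/|B|$, we see that (a) will follow from
\begin{equation}\label{f:alpha}
\sum_{y\in T'}\alpha_y\le\delta\,.
\end{equation}

Put $w=\lceil|B|/n\rceil\le2|B|/n$ and cut each fibre of $t$ into as few pieces of size at most $w$ as possible. There are at most $|B|/w+n\le2n$ pieces. Adding empty ones, we obtain a partition $B=D_1\sqcup\dots\sqcup D_{2n}$ and points $t_j\in T$ with $D_j\subseteq t_j+P$ and $|D_j|\le2|B|/n$.

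For each $y\in T'$ we define a bipartite graph $\Gamma_y$ between $B$ and $[2n]$. Given $x\in B_y$, select exactly $L$ solutions of (\ref{f:eq}), and for each of them join $x$ to the index $j$ with $x'\in D_j$. These $L$ indices are distinct. Indeed, if $(y',x')$ and $(y'',x'')$ are solutions with $x',x''\in D_j$, then $y'-y''=x''-x'\in2P$, and so $y'=y''$. Thus elements of $B_y$ have degree $L$, and the other elements of $B$ have degree $0$. If an edge $(x,j)$ comes from the solution $(y',x')$, then
\begin{equation}\label{f:links}
y'-t(x)\in y-t_j+2P\,,\qquad y-y'\in t_j-t(x)+2P\,.
\end{equation}

We first bound the degree of an index $j$ in $\Gamma_y$. Since $y'\ne t(x)$, the first inclusion in (\ref{f:links}) shows that $y'$ is $(U\cup\{y,t_j\})$-linked. It is not $U$-linked, so by (\ref{f:max}) there are at most $2\theta$ possibilities for $y'$. The element $x$ is determined by $y'$ and $x'\in D_j$. Hence
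\begin{equation}\label{f:degree}
\deg(j)\le2\theta|D_j|\le\frac{\delta|B|}{3mn}\le\frac{|B|}{3m}\,.
\end{equation}

Now choose $x_1,\dots,x_m\in B$ and $j_1,\dots,j_m\in[2n]$ uniformly and independently, and put
$$V=\{t(x_1),\dots,t(x_m),t_{j_1},\dots,t_{j_m}\}\,.$$
Let $Z_y$ be the number of pairs $(a,b)\in[m]^2$ for which $(x_a,j_b)$ is an edge of $\Gamma_y$. If $Z_y>0$, then $y$ is $(U\cup V)$-linked, by the second inclusion in (\ref{f:links}).

Put $p=L/(2n)$, so that $(m-1)^2p\le\frac12\le m^2p$. Then $\mathbb E Z_y=m^2p\alpha_y\ge\alpha_y/2$. Conditionally on $(x_a,j_b)$ being any given edge, the expectation of $Z_y$ is, by (\ref{f:degree}), at most
$$1+(m-1)p+\frac{m-1}{3m}+(m-1)^2p<3\,.$$
Therefore $\mathbb EZ_y^2\le3\,\mathbb EZ_y$, and the Cauchy--Schwarz inequality gives $\mathbb P(Z_y>0)\ge\frac13\mathbb EZ_y\ge\alpha_y/6$. Summing over $y\in T'$ and using (\ref{f:max}) once more, we get
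$$\frac16\sum_{y\in T'}\alpha_y\le\mathbb E\big(\ell(U\cup V)-\ell(U)\big)\le2m\theta=\frac\delta6\,,$$
which is (\ref{f:alpha}).
\end{proof}

\begin{theorem}\label{t:cover}
Suppose that $|A+A|\le K|A|$. Then $A\subseteq T+P$, where $T\subseteq A$, $|T|\le2K$, and $P$ is a centred coset progression with
\begin{equation}\label{f:P}
\rk(P)\ll\sqrt K\log^72K\,,\qquad\vol(P)\le\exp\big(O(\sqrt K\log^{14}2K)\big)|A|\,.
\end{equation}
\end{theorem}

\begin{proof}
Consider any covering $A\subseteq T+P$ with $P$ centred, $T\subseteq A$ and $|T|=n=2K+\Delta$, where $\Delta>0$. Put $\delta=\Delta/4$ and $L=\lceil\delta/K\rceil$. Then $n\le6KL$ and $(L+1)K<2K+\delta$.

We claim that $\ell_P(U)\ge\delta$ for some $U\subseteq T$ with $|U|\le30\sqrt{6K}$. If not, Lemma \ref{l:key} applies with $B=A$. Counting good pairs, we obtain
$$(2K+2\delta)|A|=(n-2\delta)|A|<(L+1)|A+A|<(2K+\delta)|A|\,,$$
a contradiction.

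Lemma \ref{l:merge} now gives a covering by at most $2K+\frac78\Delta$ translates, and the rank increases by $O(\sqrt K)$. Start from the covering in Corollary \ref{c:coarse} and repeat this step while $|T|>2K$. After $O(\log^72K)$ steps we have $\Delta<1$. Since the integer $|T|$ decreases at every step, at most one further step is needed. The final rank $\rho$ is $O(\sqrt K\log^72K)$, and each step multiplies the volume by at most $3^\rho$. This proves (\ref{f:P}).
\end{proof}

To remove the error terms that come from (\ref{f:P}), we describe the sets for which the number of translates cannot be reduced further.

\begin{theorem}\label{t:stability}
For every $\eps>0$ there is $\eta>0$ such that, whenever $|A+A|\le K|A|$, one of the following holds.
\begin{itemize}
\item[\rm(i)] $A$ is covered by at most $(2-\eta)K$ translates of a centred coset progression satisfying {\rm(\ref{f:P})}.
\item[\rm(ii)] $A$ is covered by at most $(2+\eps)K$ cosets of a subgroup $H$ with $|H|\le(\frac12+\eps)|A|/K$.
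\end{itemize}
\end{theorem}

\begin{proof}
Let $\eta>0$ be small and assume that (i) fails. Take $T$ and $P$ from Theorem \ref{t:cover} and put $n=|T|$. Then $(2-\eta)K<n\le2K$, and hence
\begin{equation}\label{f:tight}
2|A+A|\le(1+\eta)n|A|\,.
\end{equation}
Moreover, $\ell_{2P}(U)<\eta n$ for every nonempty $U\subseteq T$ with $|U|\le30\sqrt n$, since otherwise Lemma \ref{l:merge}, applied to $2P$, would give (i). So we may use Lemma \ref{l:key} with $2P$ in place of $P$, $L=1$ and $\delta=\eta n$, for any set $B$ with $A\subseteq B\subseteq T+2P$. We do this twice.

First take $B=A$, and choose $t$ so that $x-t(x)\in P$. There are more than $(1-2\eta)n|A|$ good pairs, and each sum occurs at most twice among them. By (\ref{f:tight}), the number of good pairs that share their sum with another good pair is at least
$$2\big((1-2\eta)n|A|-|A+A|\big)\ge(1-5\eta)n|A|\,.$$
If $(y,x)$ is such a pair, then by (b) its partner has first coordinate $t(x)$, so $y+(x-t(x))\in A$. Define
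$$F=\big\{h\in P ~:~ y+h\in A \mbox{ for at least } (1-\sqrt\eta)n \mbox{ points } y\in T\big\}\,.$$
We have $0\in F$, because $T\subseteq A$. By Markov's inequality, $x-t(x)\in F$ for all but at most $5\sqrt\eta|A|$ elements $x\in A$. Every $x$ with this property lies in $T+F$, whence
\begin{equation}\label{f:F}
|F|\ge(1-5\sqrt\eta)|A|/n\,.
\end{equation}

Next take $B=A+F$. If $x=a+h$ with $a\in A$ and $h\in F$, then $y+x=(y+h)+a\in A+A$ for at least $(1-\sqrt\eta)n$ points $y\in T$. Hence at least $(1-\sqrt\eta-2\eta)n|B|$ good pairs have their sum in $A+A$. Again each sum occurs at most twice, so (\ref{f:tight}) yields
\begin{equation}\label{f:A+F}
|A+F|\le(1+O(\sqrt\eta))|A|\,.
\end{equation}

The bound $\ell_{2P}(U)<\eta n$ for a singleton $U$ gives a set $T_0\subseteq T$ of more than $(1-\eta)n$ points for which the sets $y+2P$, $y\in T_0$, are pairwise disjoint. For each $g\in F+F\subseteq2P$ we have $y+g\in A+F$ for at least $(1-\sqrt\eta-\eta)n$ points $y\in T_0$. Thus $(1-\sqrt\eta-\eta)n|F+F|\le|A+F|$. By (\ref{f:F}) and (\ref{f:A+F}),
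$$|F+F|\le(1+O(\sqrt\eta))|A|/n<\tfrac32|F|\,.$$
By Lemma \ref{l:Kneser}, $H=F+F$ is a subgroup, and it contains $F$. Every coset of $H$ that meets $A$ contains at least $|F|$ elements of $A+F$. So the number of such cosets is at most $|A+F|/|F|\le(1+O(\sqrt\eta))n$. For $\eta$ small enough in terms of $\eps$, this gives (ii).
\end{proof}

In case (ii) there may be slightly more than $2K$ cosets. We show that any such excess forces many additive coincidences. By a {\it relation} we mean a set of $2k$ distinct elements, $k\in\{2,3\}$, which can be labelled so that
\begin{equation}\label{f:relation}
s_1+\dots+s_k=s'_1+\dots+s'_k\,.
\end{equation}

\begin{corollary}\label{c:dichotomy}
There is an absolute constant $\eta>0$ such that, whenever $|A+A|\le K|A|$, either {\rm(i)} holds or
\begin{itemize}
\item[\rm(ii$'$)] there are a subgroup $H$ with $|H|\le|A|/K$ and an integer $\nu\ge0$ such that the image $S$ of $A$ in $\Gr/H$ contains $\nu$ pairwise disjoint relations and $|S|\le2K+1+\nu/4$.
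\end{itemize}
\end{corollary}

\begin{proof}
Apply Theorem \ref{t:stability} with $\eps=2^{-13}$ and suppose that (ii) holds. Take a maximal family of pairwise disjoint relations in $S$. Let $\nu$ be their number and $W$ their union, so that $|W|\le6\nu$. The set $R=S\setminus W$ contains no relation. This has two consequences.

First, for each $g\ne0$ there are at most three $s\in R$ with $s+g\in R$. Indeed, two disjoint pairs of the form $\{s,s+g\}$ make up a relation, and $\{u,u+g\}$ meets $\{s,s+g\}$ only if $u\in\{s,s\pm g\}$.

Secondly, for each $w\in W$ there are at most twelve $s\in R$ such that $w+s=s'+s''$ with distinct $s',s''\in R$. To see this, choose one triple $\{s,s',s''\}$ for each such $s$. Its three elements are distinct, because $w\notin R$. Two disjoint triples $\{s,s',s''\}$ and $\{u,u',u''\}$ would give the relation $s'+s''+u=u'+u''+s$, so any two triples meet. A given $v\in R$ plays the role of $s$ at most once. It plays the role of $s'$ or $s''$ at most three times, by the first consequence with $g=w-v$. So there are at most $3\cdot4$ triples.

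Now consider the two-element subsets of $S$. Discard those contained in $W$. Discard also every $\{w,s\}$, with $w\in W$ and $s\in R$, that has the same sum as another two-element subset not contained in $W$. The number of discarded subsets is at most
$$\tfrac12|W|^2+3|W|^2+12|W|\le200\nu^2\,.$$
Since $R$ contains no relation, the remaining subsets have distinct sums. Let $f(s)\le|H|$ be the number of elements of $A$ in the coset $s$. The coset $s+s'$ contains at least $\frac12(f(s)+f(s'))$ elements of $A+A$. Summing over the remaining subsets, we get
$$K|A|\ge\frac{|S|-1}2\,|A|-200\nu^2|H|\,.$$
Put $\Delta=|S|-2K-1$. As $|H|\le|A|/K$, we have $\Delta K\le400\nu^2$. If $\Delta\le0$ there is nothing to prove. Otherwise $0<\Delta\le2^{-13}K$, so $\nu^2\ge2^{13}\Delta^2/400\ge16\Delta^2$, that is, $\Delta\le\nu/4$.
\end{proof}

\section{Dissociated subsets of sets with small doubling}

The proof of Theorem \ref{t:SS} in \cite{SS} rests on the estimate $|kA|\le(3ek/K)^{O(K\log^82K)}|A|$ for $k\ge K$. Theorem \ref{t:cover} removes the logarithms from the exponent.

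\begin{lemma}\label{l:growth}
If $|A+A|\le K|A|$, then $|kA|\le(2k/K)^{O(K)}|A|$ for every integer $k\ge K$.
\end{lemma}

\begin{proof}
Take $T$ and $P$ from Theorem \ref{t:cover}, and put $n=|T|\le2K$, $\rho=\rk(P)$. Then
$$|kT|\le\binom{n+k}n\le\big(e(1+k/n)\big)^n\le(5k/K)^{2K}\,.$$
By (\ref{f:vol}) and (\ref{f:P}), $|kP|\le(k/K)^\rho K^\rho\vol(P)\le(2k/K)^{O(K)}|A|$. It remains to note that $kA\subseteq kT+kP$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{t:dim}
Let $A$ be a finite nonempty subset of an abelian group with $|A+A|\le K|A|$. Then
\begin{equation}\label{f:dim1}
\dim(A)\le2K+2\log_3\frac{|A|}K+O(1)
\end{equation}
and
\begin{equation}\label{f:dim2}
\dim(A)\le\log|A|+O\Big(K\log\Big(2+\frac{\log|A|}K\Big)\Big)\,.
\end{equation}
\end{theorem}

\begin{proof}
Let $\Lambda\subseteq A$ be dissociated with $|\Lambda|=d=\dim(A)$. Both estimates are trivial if $d\le K$, so assume that $d>K$.

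The $2^d$ subset sums of $\Lambda$ lie in $\bigcup_{k=0}^d kA$, and hence $2^d\le(d+1)|dA|$. Put $u=d/K$ and $v=K^{-1}\log|A|$. Lemma \ref{l:growth} gives $u\le v+O(\log2u)$. This implies $u\le2v+O(1)$, and substituting back we obtain $u\le v+O(\log(2+v))$. This is (\ref{f:dim2}).

Let $C$ be a large absolute constant. If $\log|A|\ge CK$, then (\ref{f:dim2}) gives $d\le\frac54\log|A|\le2\log_3|A|$, which implies (\ref{f:dim1}). So we may assume that $\log|A|<CK$, and then $d\ll K$ by (\ref{f:dim2}).

Write $b(m)=\binom m{\lfloor m/2\rfloor}$. We have $b(0)=1$ and $b(2)=2$. For $j\ge1$ we have $b(2j+2)\ge3b(2j)$ and $b(2j-1)=\frac12b(2j)$. Therefore
\begin{equation}\label{f:binom}
b(m)\ge3^{(m-1)/2}\ \mbox{ for all } m\ge0\,,\qquad b(m)\ge\frac2{\sqrt3}\,3^{(m-1)/2}\ \mbox{ for even } m\ge 0\,.
\end{equation}
We now apply Corollary \ref{c:dichotomy}.

Suppose that (i) holds, so that $A\subseteq T+P$ with $|T|\le(2-\eta)K$. Partition $\Lambda$ into sets $\Lambda_y\subseteq y+P$, $y\in T$, and put $m_y=|\Lambda_y|$. Consider the subsets of $\Lambda$ that have exactly $\lfloor m_y/2\rfloor$ elements in each $\Lambda_y$. Their sums are distinct and lie in a single translate of $dP$. Hence
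$$3^{(d-|T|)/2}\le\prod_{y\in T}b(m_y)\le|dP|\le d^{\,\rk(P)}\vol(P)\,.$$
By (\ref{f:P}) and the bound $d\ll K$,
$$d\le(2-\eta)K+2\log_3|A|+O(\sqrt K\log^{14}2K)\,.$$
Since $\eta$ is an absolute constant, the error term is at most $\eta K-2\log_3K+O(1)$, and (\ref{f:dim1}) follows.

Suppose that (ii$'$) holds. For $s\in S$, let $m_s\ge0$ be the number of elements of $\Lambda$ in the coset $s$. Call one of the $\nu$ relations {\it odd} if $m_s$ is odd for all its members $s$. We form subsets of $\Lambda$ as follows. From each coset $s$ that belongs to no odd relation, take $\lfloor m_s/2\rfloor$ elements. For each odd relation, choose one of the two sides of (\ref{f:relation}), and take $(m_s+1)/2$ elements from each coset on that side and $(m_s-1)/2$ from each coset on the other side. By (\ref{f:relation}), the sums of all these subsets lie in the same coset of $H$.

If there are $\nu'$ odd relations, the number of such subsets is $2^{\nu'}\prod_{s\in S}b(m_s)$. Each of the other $\nu-\nu'$ relations has a member $s$ with $m_s$ even. So (\ref{f:binom}) gives
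$$|H|\ge(2/\sqrt3)^{\nu}\,3^{(d-|S|)/2}\,.$$
As $\log_3(4/3)>1/4$, we conclude that
$$d\le|S|-\nu/4+2\log_3|H|\le2K+1+2\log_3(|A|/K)\,,$$
which proves (\ref{f:dim1}) in this case too.
\end{proof}

\begin{example}\label{ex:sharp}
Let $m\ge1$, $0\le q\le m$ and $A=\F_3^q\times\{e_1,\dots,e_m\}\subseteq\F_3^q\times\Z^m$. Then $|A|=3^qm$ and $|A+A|=K|A|$ with $K=(m+1)/2$. Let $f_1,\dots,f_q$ be a basis of $\F_3^q$, and put
$$\Lambda=\{(0,e_i):i\in[m]\}\cup\{(\pm f_i,e_i):i\in[q]\}\,.$$
Consider a vanishing $\{0,\pm1\}$-combination of $\Lambda$. The coefficients of the elements with second coordinate $e_i$ sum to zero. If they are not all zero, then $i\le q$ and they are $1,-1,0$ in some order. The $f_i$-coordinate of the combination is then a difference of two distinct elements of $\F_3$, which is impossible. So $\Lambda$ is dissociated, and
$$\dim(A)\ge m+2q=2K-1+2\log_3\frac{|A|}{2K-1}\,.$$
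Thus (\ref{f:dim1}) is sharp up to the additive constant for all these $m$ and $q$.

For arbitrary $m$ and $q$, the set $\F_2^q\times\{e_1,\dots,e_m\}$ has the same doubling constant and dimension at least $\max\{m,q\}$. Hence the order of magnitude $K+\log|A|$ is correct in every range, and the coefficient of $\log|A|$ in (\ref{f:dim2}) cannot be lowered.
\end{example}

\section{An application to Freiman's theorem}

The Freiman--Green--Ruzsa theorem \cite{GR} places a set with $|A+A|\le K|A|$ inside a coset progression whose rank and relative size are bounded in terms of $K$. After work of Chang \cite{Chang} and Schoen \cite{Schoen}, Sanders \cite{Sanders_BR} obtained rank $K\log^{O(1)}2K$ and size $\exp(K\log^{O(1)}2K)|A|$. A linear bound for the rank alone, at the price of a larger size, was proved by Chang \cite{Chang} for the integers and by Cwalina and Schoen \cite{CS} in general. We obtain the optimal rank and the optimal size simultaneously. The progression below is not claimed to be proper.

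\begin{theorem}\label{t:Freiman}
If $|A+A|\le K|A|$, then $A$ is contained in a coset progression $Q$ with
$$\rk(Q)\le2K+O(1)\,,\qquad\vol(Q)\ll\frac{4^K}K\,|A|\,.$$
\end{theorem}

\begin{proof}
Apply Corollary \ref{c:dichotomy}. In case (i) we have $A\subseteq T+P$, and we take
$$Q=P+\Big\{\sum_{y\in T}\eps_yy ~:~ \eps_y\in\{0,1\}\Big\}\,.$$
Its rank is at most $(2-\eta)K+\rk(P)$ and its volume is at most $2^{(2-\eta)K}\vol(P)$. Both bounds now follow from (\ref{f:P}).

In case (ii$'$), consider a relation (\ref{f:relation}). Since $s_k=s'_k+\sum_{i<k}(s'_i-s_i)$, each of its $2k$ members is a $\{0,1\}$-combination of the $2k-1$ elements
$$s_1,\dots,s_{k-1}\,,\qquad s'_1-s_1,\dots,s'_{k-1}-s_{k-1}\,,\qquad s'_k\,.$$
So every element of $S$ is a $\{0,1\}$-combination of a fixed list of $|S|-\nu\le2K+1$ elements of $\Gr/H$. Lifting them to $\Gr$, we obtain a coset progression that contains $A$ and has rank at most $2K+1$ and volume at most $2^{2K+1}|H|\le2\cdot4^K|A|/K$.
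\end{proof}

For $A=\{e_1,\dots,e_m\}\subseteq\Z^m$ we have $|A|=m=2K-1$. Every progression containing this set has rank at least $m-1=2K-2$, and so has volume at least $4^{K-1}\ge4^K|A|/(8K)$. Thus both bounds in Theorem \ref{t:Freiman} are sharp up to the implied constants.

Ruzsa \cite{Ruzsa} conjectured that in a group of exponent $r$ the subgroup $\langle A\rangle$ generated by $A$ has at most $r^{O(K)}|A|$ elements. For prime $r$, sharp bounds are due to Even-Zohar \cite{EZ} and to Even-Zohar and Lovett \cite{EZL}. For general $r$, the bound $r^{(2+o(1))K}|A|$ was announced by Fox and Pham (see \cite{CFPY}) and proved independently by Jing, Kong and Roy \cite{JKR}. Theorem \ref{t:Freiman} replaces the error $o(K)$ in the exponent by a constant.

\begin{corollary}
If $\Gr$ has exponent $r\ge2$ and $|A+A|\le K|A|$, then $|\langle A\rangle|\le r^{2K+O(1)}|A|/K$.
\end{corollary}

\begin{proof}
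Let $Q$ be given by Theorem \ref{t:Freiman}, with rank $\rho$ and subgroup $H$. Since $\vol(Q)\ge2^\rho|H|$, we have
$$|\langle A\rangle|\le r^{\rho+1}|H|\le r(r/2)^\rho\vol(Q)\le r^{2K+O(1)}|A|/K\,,$$
as claimed.
\end{proof}

\section{Further remarks}

The exponent $1/2$ in the rank bound of Theorem \ref{t:cover} cannot be lowered. Let $A=\{e_i+e_j:1\le i<j\le m\}\subseteq\Z^m$. Then $|A+A|=\binom m4+O(m^3)$, so $K=(\frac1{12}+o(1))m^2$. Suppose that $A$ is covered by at most $2K$ translates of a progression of rank $\rho$. Modulo the linear span of its generators, at least $m-\rho$ of the vectors $e_i$ remain linearly independent, and their pairwise sums remain distinct. Hence $\binom{m-\rho}2\le2K$ if $\rho\le m$, and in any case $\rho\gg m\gg\sqrt K$.

Under the hypothesis $|A-A|\le K|A|$, Theorem \ref{t:cover} holds for the set $A^*=A\cup(-A)$ with $4K$ in place of $2K$. To see this, run the same proof with coverings $A^*\subseteq T+P$, $T\subseteq A^*$, starting from the covering in Corollary \ref{c:coarse} together with its negative. Suppose that $|T|=4K+2\Delta$ with $\Delta>0$. Replacing $A$ by $-A$ if necessary, we may assume that $|T\cap A|\ge2K+\Delta$. Define $\delta$ and $L$ as before, so that now $|T|\le12KL$. If $\ell_P(U)<\delta$ whenever $|U|\le30\sqrt{12K}$, apply Lemma \ref{l:key} with $B=-A$ and count only the good pairs in $(T\cap A)\times B$. Their sums lie in $A-A$, and we reach the same contradiction. So each step multiplies $\Delta$ by at most $15/16$, and the iteration ends as before. Consequently Lemma \ref{l:growth} and (\ref{f:dim2}) hold for difference sets too. A maximal dissociated subset of $A$ spans $A$, so under either hypothesis
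$$d_*(A)\le\dim(A)\ll K+\log|A|\,.$$
This removes the factors $\log\log|A|$ and $\log r$ from the bounds in \cite{CFPY}.

We have not determined the true size of the second term in (\ref{f:dim2}) when $\log|A|$ is much larger than $K$. For $A=[N]$ this is Erd\H os's problem on distinct subset sums. The recent disproof of his conjecture, reported in \cite{AB}, shows that $\dim([N])-\log N$ is unbounded, so the second term cannot be replaced by a function of $K$ alone. Similarly, when $K^{-1}\log_3|A|$ tends to a constant greater than $2$, our results give the largest possible dimension only up to a constant factor.

\end{document}
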